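\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,enumerate}
\usepackage[top=30mm,right=25mm,bottom=30mm,left=25mm]{geometry}

\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\SU}{\mathrm{SU}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\AAA}{\mathsf{A}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{theorema}{Theorem}
\renewcommand{\thetheorema}{\Alph{theorema}}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{exa}[thm]{Example}
\numberwithin{equation}{section}

\begin{document}
\title[Words in prescribed conjugacy classes]
{Words in prescribed conjugacy classes and finite simple groups of large rank}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $w_1,\ldots,w_s$ be elements of a non-abelian free group $F$, none a proper power and no two conjugate up to inversion. If $G$ is an alternating or finite classical group, we show that some surjection $F\to G$ sends the $w_j$ into arbitrarily prescribed conjugacy classes, provided that the elements of these classes have no large eigenspace. As applications, a word which is not a proper power attains every element of sufficiently large order in the classical groups over a given finite field, and the quotient of $F$ by large powers of the $w_j$ maps onto every finite simple group of sufficiently large rank.
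\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $G$ be a finite group, let $w_1,\ldots,w_s$ be words in a free group $F$, and let $C_1,\ldots,C_s$ be conjugacy classes of $G$. Is there a homomorphism $\varphi\colon F\to G$ with $\varphi(w_j)\in C_j$ for all $j$? Several well-known problems about finite simple groups are cases of this question.

For the three words $x,y,xy$, it asks whether $C_1C_2\supseteq C_3$. Thompson's conjecture, that every finite non-abelian simple group is the square of a class, is of this kind. Larsen and Tiep \cite{LT1,LT2} proved it for all sufficiently large groups, and the remaining groups are treated in the recent preprint \cite{LWZ}. See \cite{KLMS} for squares of general large classes in alternating groups. In this case, and in the case of the commutator \cite{LOST1}, the Frobenius formula turns the question into one about characters. No such formula is available for general words.

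For a single word $w$, the question asks for the set $w(G)$ of values of $w$. Shalev conjectured that a word which is not a proper power is surjective on all large finite simple groups. This fails for $\mathrm{PSL}_2(q)$ \cite{JLO}, but is expected to hold for alternating groups and groups of large rank \cite[Conjecture 4.6]{Li}. For a general word $w\ne1$ and large $G$, it is known that $|w(G)|\ge|G|^{1-\varepsilon}$ \cite{La}, with sharper bounds in \cite{LS}, and that $w(G)^2=G$ \cite{LST}. Schneider and Thom \cite{ST} showed that, in large degree, $w(G)$ is dense for the normalized Hamming or rank metric. None of these results decides whether a given class, even that of an $n$-cycle, consists of values of $w$.

In this paper we answer the question, for arbitrary systems of words, when the classes are large. Throughout, $G$ is one of the groups
\begin{equation}\label{groups}
\AAA_n,\quad \SL_n(q),\quad \SU_n(q),\quad \Sp_n(q),\quad \Omega^\epsilon_n(q),
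\end{equation}
with $q$ odd in the last case if $n$ is odd. We call $n$ the \emph{degree} of $G$. The natural module of $\AAA_n$ is its complex permutation module. For $g\in G$, let $\mu(g)$ be the largest dimension of an eigenspace of $g$ on the natural module, over an algebraic closure. Thus $n-\mu(g)$ is the support of $g$ in the sense of \cite{LT2}, and for a permutation $\mu(g)$ is the number of cycles. We say that words $w_1,\ldots,w_s$ are \emph{independent} if none is trivial or a proper power, and $w_i$ is not conjugate to $w_j^{\pm1}$ for $i\ne j$.

\begin{theorema}\label{mainA}
Let $F$ be a free group of finite rank $r\ge2$, and let $w_1,\ldots,w_s\in F$ be independent. There exists $\delta>0$ such that the following statement holds for every group $G$ in \eqref{groups}. If $g_1,\ldots,g_s\in G$ satisfy $\mu(g_j)\le\delta n$, then there is a surjective homomorphism $\varphi\colon F\to G$ with $\varphi(w_j)\in g_j^G$ for all $j$.
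\end{theorema}

The constant $\delta$ does not depend on $q$. In large degree, the condition $\mu(g)\le\delta n$ excludes at most $|G|^{1-\eta}$ elements, where $\eta>0$ depends only on $\delta$ (Lemma \ref{count}). Independence is clearly necessary. So is a bound of this shape: for $x,y,xy$ and $G=\AAA_n$, the Riemann--Hurwitz formula forces $\mu(g_1)+\mu(g_2)+\mu(g_3)\le n+2$.

For a single word, we can also reach elements with very large centralizers.

\begin{theorema}\label{mainB}
Let $w\ne1$ be a word which is not a proper power. There exists $L=L(w)$ such that, if $G$ is alternating, symplectic or orthogonal, then $w(G)$ contains every element whose minimal polynomial on the natural module has degree at least $L$. The same holds for $\SL_n(q)$ and $\SU_n(q)$, with $L$ depending on $w$ and $q$.

In particular, for fixed $q$, every element of sufficiently large order in an alternating group or in a simple classical group over $\F_q$ is a value of $w$.
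\end{theorema}

We do not prove Shalev's conjecture in full. For fixed $q$, Theorem \ref{mainB} reduces it to elements of bounded order, which our method does not reach. In the quasisimple groups \eqref{groups}, some of these elements are really missed; see Example \ref{central}.

Higman conjectured that every Fuchsian group maps onto all but finitely many alternating groups. Everitt \cite{Ev} proved this, and Liebeck and Shalev gave a second proof and studied the analogue for groups of Lie type \cite{LiSh1,LiSh2}. Theorem \ref{mainA} shows that, for large exponents, this phenomenon does not depend on any surface.

\begin{theorema}\label{mainC}
Let $F=\langle x_1,\ldots,x_r\rangle$ and $w_1,\ldots,w_s$ be as in Theorem \ref{mainA}. There exists $m_0$ such that, for all $m_1,\ldots,m_s\ge m_0$, the group
$$\langle x_1,\ldots,x_r\mid w_1^{m_1},\ldots,w_s^{m_s}\rangle$$
maps onto every alternating or simple classical group of degree $n\ge4m_0\max_jm_j$, in such a way that the image of $w_j$ has order exactly $m_j$.
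\end{theorema}

Wise's omnipotence theorem \cite{Wi} controls the orders of independent words in some finite quotient of $F$. Here the quotient, and by Theorem \ref{mainA} the conjugacy classes, are chosen in advance.

The proof of Theorem \ref{mainA} has two parts. In \S2 we prove a linear analogue of the Rokhlin lemma: an element without large eigenspaces acts as a shift on almost all of the natural module. The remaining subspace is small, but the element can behave arbitrarily there. In \S3 we construct two finite $F$-sets in which every cycle of every $w_j$ passes through a special place, called a site. After replacing the points of these sets by subspaces, we show in \S4 that $w_j$ can be multiplied by an arbitrary commutator supported at its sites, without changing the classes of the other words. By Ore's conjecture, this absorbs the remainder exactly. Character theory enters the construction only through Ore's conjecture. Theorem \ref{mainB} is proved in \S5, and Theorem \ref{mainC} in \S6, where we also estimate the image of an arbitrary word.

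Several ingredients have precedents. The use of many scales in \S2 follows Ornstein and Weiss \cite{OW}. The graphs of \S3 are those of Stallings \cite{St}, and exchanging the ends of edges is the handle operation of Higman's coset diagrams \cite{Ev}. Extending partial permutations along a word is the method used for infinite symmetric groups; see \cite{DM}. Nilpotent quotients, which we use in \S5, play a similar role in \cite{ST}.

Groups act on the right, and $[a,b]=a^{-1}b^{-1}ab$.

\section{A Rokhlin lemma for classical groups}

In order to treat the groups \eqref{groups} together, we call any of the following a \emph{space}.
\begin{enumerate}
\item[(S)] A finite set.
\item[(L)] A sum $U\oplus U^*$, where $U$ is a finite-dimensional vector space over $K=\F_q$, with the natural alternating form.
\item[(U)] A non-degenerate Hermitian space over $K=\F_{q^2}$.
\item[(Sp)] A symplectic space over $K=\F_q$.
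\item[(O)] A quadratic space over $K=\F_q$ with non-degenerate polar form.
\end{enumerate}
We write $|V|$ for the cardinality of $V$ in case (S) and for its dimension otherwise. In case (S), orthogonal means disjoint, an isometry is a bijection, and a hyperbolic plane is a set of two points. In case (L), isometries and non-degenerate subspaces are required to respect the decomposition $U\oplus U^*$, and $\mu(g)$ is computed on $U$.

Let $I(V)$ be the isometry group of $V$. Let $G(V)$ be the kernel of the sign in case (S), of the determinant in cases (L) (on $U$), (U) and (Sp), and of the determinant and spinor norm, or of the Dickson invariant, in case (O). The groups \eqref{groups} are the groups $G(V)$. We use the following facts.
\begin{enumerate}
\item[(F1)] Every isometry between non-degenerate subspaces of $V$ extends to $V$. We have $V\cong V_0\perp H^\kappa$, where $H$ is a hyperbolic plane and $|V_0|\le2$. If $-V_0$ denotes $V_0$ with its form negated, then $V_0\perp-V_0\cong H^{|V_0|}$.
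\item[(F2)] The invariants defining $G(V)$ take values in a finite abelian group independent of $V$, and they are multiplicative on orthogonal sums. If $R$ is a non-degenerate subspace with $|R|\ge2$, then $I(R)G(V)=I(V)$.
\item[(F3)] If $|V|$ exceeds an absolute constant, then every element of $G(V)$ is a commutator in $G(V)$ \cite{LOST1,LOST2}.
\end{enumerate}

Fix $g\in I(V)$. A \emph{column of height $h$} is a sequence $H,Hg,\ldots,Hg^{h-1}$ of pairwise orthogonal hyperbolic planes. We identify it with its sum, which is non-degenerate of size $2h$.

\begin{lem}\label{column}
Suppose $V$ is not of kind {\rm (S)}. Let $X$ be an orthogonal sum of $c\ge0$ columns of arbitrary heights. If $|X^\perp|\ge20h(c+\mu(g))$, then $X^\perp$ contains a column of height $h$.
\end{lem}

\begin{proof}
Write $\mu=\mu(g)\ge1$, and set $X_t=\sum_{|i|\le t}Xg^i$ and $Y_t=X_t^\perp$. Then $\dim X_t\le\dim X+4ct$, and $Y_t$ consists of the vectors $v$ with $vg^i\in X^\perp$ for all $|i|\le t$.

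Call $v\in Y_{3h}$ \emph{bad} if $vf(g)\in X_h$ for some non-zero $f=\sum_{|i|\le2h}a_it^i$ with $a_i\in K$. In that case $vf(g)$ lies in $X_h\cap X^\perp$, which has dimension at most $4ch$. The kernel of $f(g)$ has dimension at most $4h\mu$ (on $U$, in case (L)). Hence the number of bad vectors (in $U$, in case (L)) is less than $|K|^\beta$, where
$$\beta=4ch+4h\mu+4h+1.$$

We claim that there is a singular vector $v\in Y_{3h}$ which is not bad and satisfies $(vg^i,v)=0$ for $1\le i\le2h$. In case (L), these conditions hold for all $v\in Y_{3h}\cap U$, and this subspace has dimension at least $|X^\perp|/2-6ch\ge4ch+10h\mu\ge\beta$. In the other cases they amount to at most $[K:\F_q](2h+1)$ homogeneous quadratic equations over $\F_q$. By Warning's theorem \cite{War}, a solvable system of total degree $d$ in $d'>d$ variables over $\F_q$ has at least $q^{d'-d}$ solutions. So there are at least $|K|^{\dim Y_{3h}-4h-2}$ solutions in $Y_{3h}$. Since
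$$\dim Y_{3h}-4h-2\ge8ch+20h\mu-4h-2\ge\beta,$$
the claim follows.

As $v$ is not bad and $Y_h^\perp=X_h$, the functionals $(vg^i,\cdot)$ with $|i|\le2h$ are linearly independent on $Y_h$. Choose $v'\in Y_h$ such that $(v,v')=1$ and $(vg^i,v')=0$ for $0<|i|\le2h$. In case (L) we may take $v'\in U^*$, and we set $v''=v'$. In the other cases, set
$$v''=v'+\sum_{k=0}^{h-1}c_kvg^{-k}\in Y_h.$$
For $|i|<h$ we have $(vg^i,v'')=(vg^i,v')$, and for $0<i<h$ we have $(v''g^i,v'')=(v'g^i,v')+c_i$. Moreover, $(v'',v'')=(v',v')+c_0+\bar c_0$ in case (U), and $Q(v'')=Q(v')+c_0$ in case (O). We can therefore choose the $c_k$ so that $v''$ is singular and $(v''g^i,v'')=0$ for $0<i<h$. In all cases, $\langle v,v''\rangle$ is the first plane of a column of height $h$ in $X^\perp$.
\end{proof}

\begin{prop}\label{rokhlin}
For every $h\ge1$ and $\varepsilon>0$ there exists $\delta>0$ such that the following statement holds. If $V$ is a space, $g\in I(V)$, and $\mu(g)\le\delta|V|$, then $V$ contains pairwise orthogonal columns of height $h$ and of total size at least $(1-\varepsilon)|V|$.
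\end{prop}

\begin{proof}
In case (S), cut the cycles of $g$ into intervals of length $2h$. Each interval is a column, and fewer than $2h\mu(g)$ points remain.

In the other cases, choose integers $k\ge1$ and $M\ge40/\varepsilon$ with $(10/11)^k\le\varepsilon/2$. Set $h_i=hM^{k-i}$ for $1\le i\le k$, and $\delta=\varepsilon/(80h_1)$. At stage $i$, add columns of height $h_i$, orthogonal to all those already chosen, for as long as possible. Let $u_i$ be the size of the orthogonal complement of the chosen columns after stage $i$, with $u_0=|V|$. Stage $i$ contributes $(u_{i-1}-u_i)/(2h_i)$ columns, and the earlier stages contribute at most $|V|/(2Mh_i)$. By Lemma \ref{column},
$$u_i<10(u_{i-1}-u_i)+\frac{10|V|}M+20h_1\delta|V|\le10(u_{i-1}-u_i)+\frac{\varepsilon|V|}2.$$
Thus $u_i-\varepsilon|V|/2\le\frac{10}{11}(u_{i-1}-\varepsilon|V|/2)$, and so $u_k\le\varepsilon|V|$. Finally, cut all the columns into columns of height $h$.
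\end{proof}

\section{Two finite actions of a free group}

In this section, $F$ is free on a finite set $\mathcal X$ containing a distinguished letter $z$. The words $w_1,\ldots,w_s$ are independent and cyclically reduced, and each begins with $z^4$. We will see in \S4 that this entails no loss of generality.

Write $w_j=y(j,0)\,y(j,1)\cdots y(j,\ell_j-1)$, with letters in $\mathcal X^{\pm1}$. A \emph{phase} is a pair $\pi=(j,t)$ with $t\in\Z/\ell_j\Z$, and $\pi+1$ means $(j,t+1)$. Let $k=\sum_j\ell_j$ be the number of phases. Each phase has a forward word and a backward word,
$$y(\pi)\,y(\pi+1)\cdots\qquad\text{and}\qquad y(\pi-1)^{-1}y(\pi-2)^{-1}\cdots.$$
These $2k$ infinite periodic words are pairwise distinct, because the $w_j$ are independent and no non-trivial element of $F$ is conjugate to its inverse. Fix $\Lambda\ge1$ such that
\begin{equation}\label{diverge}
\text{any two of these $2k$ words differ within their first $\Lambda$ letters.}
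\end{equation}
This is the only way in which independence will be used.

A \emph{graph} is a finite set of vertices with a partially defined injection $v\mapsto vx$ for each $x\in\mathcal X$. We regard $v\to vx$ as an edge labelled $x$, with \emph{tail} $v$. A \emph{slot} is a pair $(v,y)$, with $y\in\mathcal X^{\pm1}$, such that $vy$ is undefined. A graph without slots is the same as a finite $F$-set.

A \emph{state} is a pair $(v,\pi)$ of a vertex and a phase. If $vy(\pi)$ is defined, there is a \emph{step} from $(v,\pi)$ to $(vy(\pi),\pi+1)$. We denote it by $(e,\pi)$, where $e$ is the edge which it crosses. The steps arrange the states into disjoint directed cycles, called \emph{circuits}, and maximal directed paths, called \emph{strands}. A strand may consist of a single state. A strand with first state $(v,\pi)$ and last state $(v',\pi')$ \emph{begins} at the slot $(v,y(\pi-1)^{-1})$ and \emph{ends} at the slot $(v',y(\pi'))$. At most $k$ strands begin or end at any one slot. In an $F$-set, the circuits with phases $(j,\cdot)$ correspond to the cycles of $w_j$.

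\begin{lem}\label{link}
Let $\Delta$ be a graph. Suppose given a set of ordered pairs $(\sigma,\sigma')$ of strands, in which each strand occurs at most once in each position, and which contains no closed chain $(\sigma_1,\sigma_2),\ldots,(\sigma_p,\sigma_1)$. For each pair, let $d\ge4\Lambda$ be such that the last phase of $\sigma$ plus $d$ is the first phase of $\sigma'$. Then $\Delta$ is contained in a graph $\Delta'$ with the following properties.
\begin{enumerate}[\rm(i)]
\item For each pair, the last state of $\sigma$ is joined to the first state of $\sigma'$ by a sequence of $d$ steps, called a \emph{link}, which crosses no edge of $\Delta$.
\item Every circuit of $\Delta'$ is a circuit of $\Delta$.
\item No strand of $\Delta'$ begins and ends at the same slot.
\end{enumerate}
\end{lem}

\begin{proof}
Attach an infinite tree at each slot of $\Delta$, so that no slots remain. Every strand of $\Delta$ then continues into the trees along a forward ray and a backward ray. Distinct rays from the same vertex of $\Delta$ read distinct words. By \eqref{diverge}, the vertices at distance $\Lambda$ along all the rays, which we call their \emph{tips}, are pairwise distinct. Retain only $\Delta$ and the first $\Lambda$ edges of each ray. The tips now have valence one.

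For each pair $(\sigma,\sigma')$, join the forward tip of $\sigma$ to the backward tip of $\sigma'$ by a new path of length $d-2\Lambda\ge2\Lambda$, labelled by the appropriate part of the forward word. We call this path a \emph{bridge}. As the words are cyclically reduced, the result is a graph $\Delta'$, and (i) holds.

A strand or circuit of $\Delta'$ which meets $\Delta$ is either a circuit of $\Delta$, or a chain of strands of $\Delta$ and links, extended by two rays to two distinct tips. Now consider one which does not meet $\Delta$. By \eqref{diverge}, it cannot follow $\Lambda$ consecutive edges of a bridge in either direction, for otherwise it would contain the corresponding link. So it lies inside a bridge, or inside one of the trees extended by fewer than $\Lambda$ edges along the adjacent bridges. It traces a reduced path in a tree, and hence visits no vertex twice. If it consists of a single state $(v,\pi)$, its two slots differ because $y(\pi-1)^{-1}\ne y(\pi)$. This proves (ii) and (iii).
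\end{proof}

We now describe the graph to which Lemma \ref{link} will be applied. A \emph{$j$-segment} is a path labelled $w_j$, and a \emph{$j$-circle} is a cycle of length $\ell_j$ labelled $w_j$. Either is called a \emph{$j$-site}, and its initial vertex is its \emph{base}. The first four edges $e_1,\ldots,e_4$ of a site are labelled $z$; we call them \emph{marked}. The $\ell_j$ steps starting from the base in phase $(j,0)$ are \emph{principal}. They form a strand in a segment and a circuit in a circle. Each site is accompanied by four isolated edges $e'_1,\ldots,e'_4$ labelled $z$, its \emph{mirror edges}. Note that every step across an isolated edge is a strand by itself.

By \eqref{diverge}, a non-principal step $(e_i,\pi)$ of a $j$-circle lies on a strand with fewer than $\Lambda$ steps. Let $d(j,i,\pi)$ be the number of steps which follow it on that strand. We attach the same number to the step $(e_i,\pi)$ of a $j$-segment. The segment maps onto the circle, so along any strand of a site these numbers decrease by exactly the number of steps taken.

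Let $\Delta$ be the disjoint union of the following graphs:
\begin{itemize}
\item one $j$-circle for each $j$;
\item $k^2+k+3$ isolated edges labelled $x$, for each $x\in\mathcal X$, called \emph{spare edges};
\item two $j$-segments for each step of phase $(j,\cdot)$ across a spare edge;
\item the mirror edges of all these sites.
\end{itemize}
Fix a common multiple $D\ge6\Lambda$ of the $\ell_j$. We prescribe three kinds of links.
\begin{enumerate}
\item[(L1)] Let $\sigma$ be a non-principal strand of a $j$-site whose steps across marked edges are $(e_{i_1},\pi_1),\ldots,(e_{i_p},\pi_p)$, in this order, with $p\ge1$. Link
$$\sigma\to(e'_{i_p},\pi_p)\to\cdots\to(e'_{i_1},\pi_1)$$
in such a way that $(e'_{i_a},\pi_a)$ occurs exactly $(d(j,i_a,\pi_a)+1)D$ steps after $(e_{i_a},\pi_a)$.
\item[(L2)] For each $j$-site and $i=1,2$, link $(e'_i,(j,i-1))$ to $(e'_{i+2},(j,i+1))$, so that the second step occurs exactly $D+2$ steps after the first.
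\item[(L3)] For each step across a spare edge, link the principal strand of its first segment to this step, and link this step to the principal strand of its second segment. Any admissible lengths will do.
\end{enumerate}
To see that (L1) is admissible, write $d_a=d(j,i_a,\pi_a)$ and let $t_a$ be the time of the step $(e_{i_a},\pi_a)$. Then $t_a+d_a=t_*$ is independent of $a$, and the last step of $\sigma$ occurs no later than $t_*$. The mirror steps are to occur at the times $t_*+D+d_a(D-1)$, and $d_p<\cdots<d_1$. Hence every link has length at least $D-2\ge4\Lambda$. The phases match because $\ell_j\mid D$ for all $j$.

There are no closed chains among these links. Let $\Delta'$ be the graph given by Lemma \ref{link}, and let $N$ be its number of vertices. Its only circuits are the principal circuits of the circles.

\begin{prop}\label{closing}
There are $F$-sets $\Gamma^0$ and $\Gamma^1$, of cardinalities $N$ and $N+1$, each containing all the edges of $\Delta'$ except possibly the spare ones, such that
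\begin{enumerate}[\rm(i)]
\item every element of $F$ acts as an even permutation;
\item for each $j$, every cycle of $w_j$ contains the base of a $j$-site.
\end{enumerate}
\end{prop}

\begin{proof}
Start with $\Delta'$, or with $\Delta'$ and one isolated vertex. We first add edges without creating circuits, preserving property (iii) of Lemma \ref{link}.

Consider the auxiliary graph whose vertices are the slots and whose edges are the strands. It has no loops and has valence at most $k$. For each $x\in\mathcal X$, there are as many slots $(\cdot,x)$ as slots $(\cdot,x^{-1})$. If this number exceeds $k^2+k+1$, we can choose slots $(v,x)$ and $(v',x^{-1})$ at distance at least $3$ in the auxiliary graph. Add the edge $v\to v'$ with label $x$. Each new step joins a strand at one of these slots to a strand at the other. The far ends of these two strands are distinct from each other and from the two chosen slots. So no circuit is created, and property (iii) persists.

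Eventually at most $k^2+k+1$ pairs of slots $(v,x)$, $(v',x^{-1})$ remain for each $x$. For each such pair, remove a spare edge $u\to u'$ labelled $x$, and add the edges $v\to u'$ and $u\to v'$. We now have an $F$-set. If $x$ acts as an odd permutation, exchange the heads of two unused spare edges labelled $x$. This gives (i).

A circuit which is not the principal circuit of a circle must cross one of the edges added in the last paragraph. That edge occupies a slot vacated by a spare edge. Hence the circuit contains the first or last state of a former step across that spare edge, and with it the adjacent link from (L3) and the principal strand of a segment. These are intact, since they cross no spare edge. This proves (ii).
\end{proof}

\section{Words in prescribed classes}

In this section we prove Theorem \ref{mainA}. At first we keep the notation of \S3. Let $W^0,W^1$ be spaces of the same kind, let $\Gamma=\Gamma^0\sqcup\Gamma^1$, and set
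\begin{equation}\label{model}
V=\mathop{\perp}_{v\in\Gamma}W_v,\qquad\text{where $W_v$ is a copy of $W^i$ for $v\in\Gamma^i$.}
\end{equation}
Permuting the summands defines a homomorphism $\varphi_0\colon F\to I(V)$. By Proposition \ref{closing}(i), its image lies in the derived group of $I(V)$, and hence in $G(V)$. Let $S_j$ be the set of bases of the $j$-sites in both parts of $\Gamma$, and let $B_j=\perp_{v\in S_j}W_v$.

\begin{prop}\label{absorb}
For any $a_j,b_j\in G(B_j)$, $1\le j\le s$, there is a homomorphism $\varphi\colon F\to G(V)$ such that $\varphi(w_j)$ is conjugate in $G(V)$ to $[a_j,b_j]\,\varphi_0(w_j)$ for all $j$.
\end{prop}

\begin{proof}
Set $(c_{j,1},c_{j,2},c_{j,3},c_{j,4})=(a_j^{-1},b_j^{-1},a_j,b_j)$. Let $E_{j,i}$ be the set of marked edges $e_i$ of all $j$-sites in $\Gamma$, and let $E'_{j,i}$ be the corresponding set of mirror edges. Each of these sets is indexed by $S_j$, so the sum of the spaces at its tails is identified with $B_j$. All these edges are distinct and labelled $z$, so their tails are distinct. Let $\gamma\in G(V)$ act as $c_{j,i}$ at the tails of $E_{j,i}$, as $c_{j,i}^{-1}$ at the tails of $E'_{j,i}$, and trivially elsewhere. Define
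$$\varphi(z)=\gamma\,\varphi_0(z),\qquad\varphi(x)=\varphi_0(x)\quad(x\in\mathcal X,\ x\ne z).$$

Fix an index $m$. Let $\tilde V$ be the sum of copies $V_t$ of $V$, for $t\in\Z/\ell_m\Z$, and let $T$ be the isometry of $\tilde V$ which maps $V_t$ to $V_{t+1}$ by $\varphi(y(m,t))$. Then $T^{\ell_m}$ acts on the copy with $t=0$ as $\varphi(w_m)$. The summands of $\tilde V$ are indexed by the states with phases $(m,\cdot)$, and $T$ carries them along the steps, with the following exceptions. If $\pi=(m,t)$ and $y(\pi)=z^{\pm1}$, then the steps $(e,\pi)$, $e\in E_{j,i}$, jointly apply the operator $c_{j,i}^{\pm1}$. The steps $(e,\pi)$, $e\in E'_{j,i}$, jointly apply its inverse. We call these families of steps the \emph{gates} $(E_{j,i},\pi)$ and $(E'_{j,i},\pi)$.

Suppose that two gates indexed by $S_j$ have operators $c$ and $c^{-1}$. Suppose also that, for each index in $S_j$, the step of the second gate occurs exactly $d$ steps after that of the first, and that no step of any gate lies between them. The intermediate states then form $d$ disjoint layers, each indexed by $S_j$ and contained in a single $V_t$. Let $\Phi$ act as $c$ on each layer and trivially elsewhere. Then $\Phi T\Phi^{-1}$ is obtained from $T$ by deleting the two gates. Since $\Phi\in\prod_tG(V_t)$, deleting them does not change the $G(V)$-class of the operator induced by $T^{\ell_m}$.

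By (L2), we can delete in this way the four gates $(E'_{m,i},(m,i-1))$. Next consider a gate $(E_{j,i},\pi)$ with $\pi\ne(j,i-1)$. By (L1), it is followed by $(E'_{j,i},\pi)$ after $(d(j,i,\pi)+1)D$ steps, for every index in $S_j$. The only gate steps in between are non-principal marked steps with a smaller value of $d(\cdot,\cdot,\cdot)$, together with their mirror steps. So all these pairs of gates can be deleted, in increasing order of $d(j,i,\pi)$.

Only the four principal gates $(E_{m,i},(m,i-1))$ remain. Their combined effect is to apply $c_{m,1}c_{m,2}c_{m,3}c_{m,4}=[a_m,b_m]$ to $B_m$ and then to apply $\varphi_0(w_m)$.
\end{proof}

\begin{thm}\label{classes}
Let $w_1,\ldots,w_s$ be independent elements of a finitely generated free group $F$. There exists $\delta>0$ such that, if $V$ is a space and $g_1,\ldots,g_s\in G(V)$ satisfy $\mu(g_j)\le\delta|V|$, then some homomorphism $F\to G(V)$ sends each $w_j$ to a $G(V)$-conjugate of $g_j$.
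\end{thm}

\begin{proof}
(a) We first reduce to the situation of \S3. Let $x_1,\ldots,x_r$ be a basis of $F$. Adjoin a new generator $z$, and apply the automorphism of $F*\langle z\rangle$ given by $x_i\mapsto x_iz^{4i}$, $z\mapsto z$. This preserves independence. In a cyclically reduced word, a power of $z^4$ is inserted between any two cyclically consecutive letters, and this power is trivial only when a negative letter is followed by a positive one. So no letters $x_i^{\pm1}$ cancel, and each resulting cyclic word contains $z^4$ or $z^{-4}$. Conjugating $w_j$, and inverting $w_j$ and $g_j$ if necessary, we may assume that $w_j$ is cyclically reduced and begins with $z^4$.

\smallskip
(b) Since $\mu(g_j)\ge1$, we may assume that $|V|$ is as large as we please by decreasing $\delta$. Write $V=V_0\perp H^\kappa$ as in (F1), and choose integers $\alpha,\beta\ge0$ with $N\alpha+(N+1)\beta=\kappa-N|V_0|$. Then $V$ has the form \eqref{model}, with
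$$W^0=(-V_0)\perp H^\alpha,\qquad W^1=V_0\perp H^\beta.$$
By Proposition \ref{absorb} and (F3), it suffices to show for each $j$ that $g_j$ is conjugate in $G(V)$ to an element of $G(B_j)\varphi_0(w_j)$, and that $|B_j|$ is large. Fix $j$, and write $g=g_j$, $w=w_j$, and $g_0=\varphi_0(w)$.

By Proposition \ref{closing}(ii), the set $\Gamma$ is partitioned into intervals $v,vw,\ldots,vw^{d-1}$ whose last vertex, and no other, lies in $S_j$. Here $d\le N+1$. The bases of the two $j$-circles are fixed by $w$, so they form intervals of length $1$. Let $R\subseteq B_j$ be the sum of their two spaces. Then
\begin{equation}\label{R}
|R|=|W^0|+|W^1|\ge\frac{|V|}{N+1}.
\end{equation}

\smallskip
(c) Consider any other interval, with first vertex $v$ and length $d$. By (F1), $W_v$ embeds in a sum of $c$ hyperbolic planes, where $2c\le|W_v|+2$. We want to assign to this interval $c$ columns for $g$ of height $d$, in such a way that all assigned columns are pairwise orthogonal.

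Set $h=(N+1)!$. A column of height $h$ can be cut into $h/d$ columns of height $d$. There are at most $2N+1$ intervals, and their lengths add up to at most $2N+1$. It therefore suffices to have pairwise orthogonal columns of height $h$ with total size at least
$$|V|-|R|+(2N+1)(2+2h).$$
By \eqref{R}, this is at most $(1-\varepsilon)|V|$ for $\varepsilon=1/(2N+2)$ and $|V|$ large. So Proposition \ref{rokhlin} provides the columns, if $\delta$ is small enough.

\smallskip
(d) For each of these intervals, choose an isometric embedding $\theta$ of $W_v$ into the sum of the first planes of its columns. Extend it to the rest of the interval by $\xi g_0^i\mapsto\xi\theta g^i$, for $\xi\in W_v$ and $0\le i<d$. This defines an isometric embedding $\theta\colon R^\perp\to V$. By (F1) it extends to an element of $I(V)$, and by (F2) we can modify the extension on $R$ so that $\theta\in G(V)$.

By construction, $\theta g\theta^{-1}$ agrees with $g_0$ on $W_u$ for every $u\notin S_j$. Hence $\theta g\theta^{-1}g_0^{-1}$ is an element of $G(V)$ which is trivial on $B_j^\perp$. By (F2) it lies in $G(B_j)$. Finally, $|B_j|\ge|R|$ is large by \eqref{R}.
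\end{proof}

\begin{proof}[Proof of Theorem \ref{mainA}]
Only surjectivity remains. We claim that, in large degree, $G$ contains elements $t_1,t_2$, with $\mu(t_i)$ bounded by an absolute constant, such that any conjugate of $t_1$ and any conjugate of $t_2$ generate $G$.

For classical groups, the last property is proved in \cite[\S5]{KLS} for the elements listed in \cite[Table 1]{KLS}. These elements are semisimple and have a bounded number of irreducible constituents on the natural module, so $\mu(t_i)$ is bounded. For $\AAA_n$, choose a prime $p$ with $n/2<p\le n-3$. Take the cycle types $(p,n-p)$ and $(n-2,2)$ if $n$ is even, and $(p,n-p-1,1)$ and $(n)$ if $n$ is odd. Any two elements of these types generate a transitive group containing a $p$-cycle. This group is primitive because $p>n/2$, and so it is $\AAA_n$ by Jordan's theorem.

Since $r\ge2$, we can extend $w_1,\ldots,w_s$ to an independent family by two words of the form $x_1x_2^a$. Apply Theorem \ref{classes} to this family and to $g_1,\ldots,g_s,t_1,t_2$, after decreasing $\delta$ so that the hypothesis also holds for $t_1$ and $t_2$.
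\end{proof}

\section{Elements with large minimal polynomial}

In this section we prove Theorem \ref{mainB}. Fix a word $w\ne1$ which is not a proper power. The idea is to split off repeated small blocks of $g$, which can be attained by algebraic constructions, until Theorem \ref{classes} applies to what is left.

A \emph{block} is a pair $(E,\gamma)$, where $E$ is a non-zero space, $\gamma\in I(E)$, and $E$ has no proper non-zero non-degenerate invariant subspace. Every pair $(V,g)$ is an orthogonal sum of blocks.

\begin{lem}\label{blocks}
If $(E,\gamma)$ is a block, then $\mu(\gamma)\le2$.
\end{lem}

\begin{proof}
This is well known; see \cite{Wa}. In case (S), $\gamma$ is a cycle, and in case (L), $U$ is a cyclic module. In the other cases, choose a primary component $E_f$, and let $E_{f^*}$ be the primary component dual to it. Let $Z\subseteq E_f$ be a cyclic submodule of maximal length, and let $Z'\subseteq E_{f^*}$ be a cyclic submodule not orthogonal to the socle of $Z$. The pairing of $Z$ with $Z'$ is then perfect. If neither $Z$ nor $Z'$ is non-degenerate, then each is orthogonal to its own socle, and it follows that $Z+Z'$ is non-degenerate. So $E$ is a sum of at most two cyclic modules.
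\end{proof}

\begin{lem}\label{selfdual}
For every $b$ there exists $M$ such that the following statement holds for all $q$. If $d\le b$ and $\gamma\in\GL_d(q)$ is similar to $\gamma^{-1}$, then $\gamma^{\oplus M}\in w(\GL_{dM}(q))$.
\end{lem}

\begin{proof}
In this proof, ``bounded'' means bounded in terms of $w$ and $b$. We begin with a remark which will also be used later:
\begin{equation}\label{nilp}
\text{for each $m\ge1$, there is a finite quotient $Q$ of $F$ in which $w$ is central of order $m$.}
\end{equation}
Indeed, $w$ is central of infinite order in a suitable free nilpotent quotient of $F$, and the quotient of that group by $\langle w^m\rangle$ is residually finite.

We first work over $\bar\F_q$. There $\gamma$ is a direct sum of matrices $\sigma\otimes J_a$, where $J_a$ is a unipotent Jordan block and $\sigma$ is $1$, $-1$, or $\mathrm{diag}(\lambda,\lambda^{-1})$ with $\lambda\ne\pm1$. The set of values of $w$ in general linear groups is closed under direct sums and tensor products. So it suffices to attain a bounded multiple of each of $-1$, $\mathrm{diag}(\lambda,\lambda^{-1})$, and $J_a$.

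For $-1$, take $m=2$ in \eqref{nilp} and induce the sign character of $\langle w\rangle$ to $Q$. For $\mathrm{diag}(\lambda,\lambda^{-1})$, we argue as in \cite[\S2]{BZ}. The function $\mathrm{tr}\circ w$ on $\SL_2^r$ is non-constant, because word maps are dominant \cite{Bo}. Every unit in the coordinate ring of $\SL_2^r$ is constant, so this function takes the value $\lambda+\lambda^{-1}$.

For $J_a$, consider the Magnus expansion $w(1+X_1,\ldots,1+X_r)=1+f+\cdots$ over $\bar\F_q$, where $f\ne0$ is homogeneous of degree $c\ge1$ and the omitted terms have higher degree. The degree $c$ is bounded, since it is the same as in characteristic zero for all but finitely many primes. By Amitsur's theorem \cite{Am}, generic matrices of size $c+1$ generate a subring of a division ring, and they do not satisfy the identity $f=0$. So there are matrices $A_1,\ldots,A_r$ of size $c+1$ with $f(A_1,\ldots,A_r)$ invertible. Over $\bar\F_q[t]/(t^{ac})$, the matrix $w(1+tA_1,\ldots,1+tA_r)-1$ is $t^c$ times an invertible matrix. Regarded as a linear map over $\bar\F_q$, this value of $w$ is therefore similar to $J_a^{\oplus c(c+1)}$.

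Thus the equation $w(x_1,\ldots,x_r)=\gamma^{\oplus M'}$ has a solution over $\bar\F_q$ for some bounded $M'$. It defines a variety of bounded complexity over $\F_q$. By B\'ezout's theorem and the Lang--Weil estimate, it has a solution over an extension of some bounded degree $e$. Restricting scalars shows that $\gamma^{\oplus eM'}$ is a value of $w$ over $\F_q$. Let $M$ be a common multiple of all possible values of $eM'$.
\end{proof}

\begin{prop}\label{repeat}
For every $b$ there exists $M$, depending only on $w$, on $b$, and in cases {\rm (L)} and {\rm (U)} on $q$, such that the following statement holds. If $(E,\gamma)$ is a block with $|E|\le b$, then
$$(E,\gamma)^{\perp(M+1)}\cong(E,\gamma)\perp(E',\gamma'),\qquad\text{where }\gamma'\in w(G(E')).$$
\end{prop}

\begin{proof}
In cases (S), (L) and (U) there are only finitely many blocks to consider, so we may fix one. Apply \eqref{nilp} with $m$ the order of $\gamma$, let $w$ act on $E$ as $\gamma$, and induce this action to $Q$. We obtain an action of $F$ by isometries on an orthogonal sum of copies of $E$, in which $w$ acts as $\gamma$ on each copy. By (F2), a suitable multiple of this action has image in the corresponding group $G(\cdot)$.

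In cases (Sp) and (O), $\gamma$ is similar to $\gamma^{-1}$. Let $M_1$ be given by Lemma \ref{selfdual}, and set $M=4M_1$. Over any finite field, the standard symmetric bilinear form in $M+1$ variables is isometric to $\langle1\rangle\perp P^{M/2}$, where $P$ has Gram matrix $\left(\begin{smallmatrix}0&1\\1&0\end{smallmatrix}\right)$. Tensoring with $E$ gives the required decomposition, with $E'=U\oplus U^*$. Here $U$ and $U^*$ are totally singular and invariant, and $\gamma'$ acts on $U$ as $\gamma^{\oplus2M_1}$. By Lemma \ref{selfdual}, this is a value of $w$ at matrices of the form $x_i\oplus x_i$. Their images under $\GL(U)\to I(E')$ lie in $G(E')$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{mainB}]
Let $\delta$ be given by Theorem \ref{classes} for the single word $w$. Set $b=\lceil4/\delta\rceil$, and let $M$ be given by Proposition \ref{repeat}.

There is a bound $C$ for the number of isometry types of blocks of size at most $b$ which have any one given eigenvalue. In cases (S), (L) and (U) this is clear, with $C$ depending on $q$ in the last two. In cases (Sp) and (O), $C$ can be taken independent of $q$. Indeed, an eigenvalue and the size of a block determine its characteristic polynomial, and the number of classes with a given characteristic polynomial is bounded in terms of the dimension \cite{Wa}. Set $L=\lceil4CM/\delta\rceil$.

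Let $g\in G(V)$ have minimal polynomial of degree at least $L$. Decompose $(V,g)$ into blocks, and apply Proposition \ref{repeat} whenever a type of block of size at most $b$ occurs more than $M$ times. We obtain
$$(V,g)\cong(V',g')\perp(V'',g''),\qquad g'\in w(G(V')).$$
Every type of block which occurred in $V$ still occurs in $V''$, and those of size at most $b$ occur at most $M$ times. Hence $g''$ has the same minimal polynomial as $g$, so $|V''|\ge L$. By Lemma \ref{blocks},
$$\mu(g'')\le2\Bigl(CM+\frac{|V''|}b\Bigr)\le\delta|V''|.$$
By (F2), $g''\in G(V'')$. Theorem \ref{classes} now gives $g''\in w(G(V''))$, and therefore $g\in w(G(V))$.

For the last statement, note that for fixed $q$ the order of $g$ is bounded in terms of the degree of its minimal polynomial. Moreover, an element of large order in $G/\mathbf Z(G)$ lifts to an element of large order in $G$.
\end{proof}

\begin{exa}\label{central}
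{\em Let $w=[x,y^{-1}x^2y]$, let $q$ be odd, and suppose that $w(x,y)=-I$ in $\SL_n(q)$. Then $x$ is conjugate to $-x$, so every eigenvalue of $x^2$ has even multiplicity. Also $x^2$ is conjugate to $-x^2$, and so $4\mid n$. Thus $w$, which is not a proper power, misses $-I$ whenever $n\equiv2\pmod4$. The hypothesis on $g$ in Theorem \ref{mainB} therefore cannot simply be replaced by a lower bound on $n$.}
\end{exa}

\section{Simple quotients and word images}

\begin{proof}[Proof of Theorem \ref{mainC}]
Let $\delta$ be as in Theorem \ref{mainA}, and set $m_0=\lceil2/\delta\rceil$. Let $m\ge m_0$ and $n\ge4m_0m$. By (F1), we can write $V=(H^c)^m\perp V_1$, with $c>0$ even and $|V_1|\le4m$. Let $g$ permute the $m$ copies of $H^c$ cyclically and act trivially on $V_1$. Since $c$ is even, (F2) shows that $g\in G(V)$. Its order is $m$, both in $G(V)$ and modulo the center. A cyclic permutation matrix has one-dimensional eigenspaces in every characteristic, so
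$$\mu(g)\le\frac nm+4m\le\delta n.$$
Apply Theorem \ref{mainA} to these elements for $m=m_1,\ldots,m_s$, and pass to the simple quotient.
\end{proof}

We conclude by counting the elements to which Theorem \ref{mainA} does not apply.

\begin{lem}\label{count}
For every $\delta>0$ there exists $\eta>0$ such that, if $n$ is sufficiently large, at most $|G|^{1-\eta}$ elements $g\in G$ satisfy $\mu(g)>\delta n$.
\end{lem}

\begin{proof}
The average of $n^{\mu(g)}$ over the symmetric group is $\binom{2n-1}n\le4^n$. So the proportion in question in $\AAA_n$ is at most $2\cdot4^nn^{-\delta n}$.

Now let $G$ be classical, and work over $\bar\F_q$. Suppose that $g$ has an eigenspace of dimension $\mu>\delta n$, with eigenvalue $\lambda$. The $\lambda^{-1}$-eigenspace on the dual module has the same dimension. Choose subspaces $P$ and $P'$ of these two eigenspaces, each of dimension at least $\mu/4-1$, which annihilate each other. In the symplectic and orthogonal cases, we identify the module with its dual, and choose them with $P\cap P'=0$ and $P+P'$ totally singular. The root elements attached to pairs of vectors in $P\times P'$ commute with $g$, and they generate a connected unipotent group of dimension $\dim P\cdot\dim P'$. Hence $|\mathbf C_G(g)|\ge q^{(\delta n/4-1)^2}$. Since $G$ has $O(q^n)$ conjugacy classes \cite{FG} and $|G|\le q^{n^2}$, the lemma follows.
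\end{proof}

\begin{cor}
The following statements hold for the groups \eqref{groups} of sufficiently large degree, in terms of the words involved.
\begin{enumerate}[\rm(i)]
\item Let $w=v^m$, where $v\ne1$ is not a proper power and $m\ge1$. Then $w(G)$ contains all but at most $|G|^{1-\eta}$ of the $m$th powers in $G$, where $\eta>0$ depends only on $v$.
\item Let $u,v$ be independent words, which may share variables, and let $t$ be a new variable. Then the word $u\,t^{-1}vt$ is surjective on $G$.
\end{enumerate}
\end{cor}

\begin{proof}
By Theorem \ref{classes}, an $m$th power which is not a value of $w$ has the form $g^m$ with $\mu(g)>\delta n$. So (i) follows from Lemma \ref{count}. For (ii), let $g\in G$. By Lemma \ref{count}, there is $a\in G$ with $\mu(a)\le\delta n$ and $\mu(a^{-1}g)\le\delta n$. By Theorem \ref{classes}, there is a homomorphism sending $u$ to $a$ and $v$ to a conjugate of $a^{-1}g$. It remains to choose the value of $t$.
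\end{proof}

\end{document}
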